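\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\thr}{\varsigma}
\newcommand{\sloc}{\mathrm{sloc}}
\newcommand{\fst}{\mathfrak{g}_1}
\newcommand{\snd}{\mathfrak{g}_2}
\newcommand{\dsnd}{\mathfrak{g}_2^*}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\vecU}{\mathbf{U}}
\newcommand{\hT}{\mathrm{T}}
\newcommand{\hS}{\mathrm{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
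\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\title[The optimal gap for spectral multipliers on $2$-step groups]{Spectral multipliers on $2$-step groups: the optimal gap below the homogeneous dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a homogeneous sub-Laplacian on a $2$-step stratified group whose layers have dimensions $d_1$ and $d_2$, and let $Q=d_1+2d_2$. Martini and M\"uller proved that the sharp threshold $\thr$ in the associated Mihlin--H\"ormander theorem satisfies $(d_1+d_2)/2\le\thr<Q/2$, and it was recently found that the first inequality can be strict. We determine how close to $Q/2$ the threshold can be. For every $d_2$, the least possible value of $Q-2\thr$ is an explicit integer $\gamma(d_2)=\frac32d_2^{2/3}-d_2^{1/3}+O(1)$. We also find the least value when $d_1$ is prescribed as well, except for a narrow range of dimensions next to those of the free groups.
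\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a $2$-step stratified group with Lie algebra $\fst\oplus\snd$, and set $d_j=\dim\mathfrak g_j$. Its topological and homogeneous dimensions are $d=d_1+d_2$ and $Q=d_1+2d_2$. A basis $X_1,\dots,X_{d_1}$ of $\fst$ determines the homogeneous sub-Laplacian $\opL=-\sum_jX_j^2$. We are concerned with the amount of smoothness of a bounded Borel function $F$ that makes $F(\opL)$ bounded on $L^p(G)$.

Fix a nonzero $\eta\in C_c^\infty((0,\infty))$ and put $\|F\|_{L^q_{\alpha,\sloc}}=\sup_{t\ge0}\|F(t\,\cdot)\eta\|_{L^q_\alpha}$, where $L^q_\alpha$ is the Sobolev space of order $\alpha$. Following \cite{MM16}, let $\thr_-(\opL)$, $\thr(\opL)$ and $\thr_+(\opL)$ be the infima of the $\alpha\ge0$ for which, respectively,
\begin{align*}
\|F(\opL)\|_{L^p\to L^p}&\le C_p\|F\|_{L^\infty_{\alpha,\sloc}} &&\text{for all $F$ and all $p\in(1,\infty)$,}\\
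\|F(\opL)\|_{L^1\to L^{1,\infty}}&\le C\|F\|_{L^2_{\alpha,\sloc}} &&\text{for all $F$,}\\
\sup_{t>0}\|F(t\opL)\|_{L^1\to L^1}&\le C\|F\|_{L^2_\alpha} &&\text{for all $F$ supported in $[-1,1]$.}
\end{align*}
Christ \cite{Ch} and Mauceri and Meda \cite{MaMe} proved that $\thr(\opL)\le Q/2$, in any step. M\"uller and Stein \cite{MS} and Hebisch \cite{He} discovered that $d/2$ derivatives are enough on groups of Heisenberg type. The general result in step two is the following \cite[Theorem 3]{MM16}.

\begin{thm}[Martini and M\"uller]\label{thm:MM}
For every homogeneous sub-Laplacian on a $2$-step group,
\[
d/2\le\thr_-(\opL)\le\thr(\opL)\le\thr_+(\opL)<Q/2 .
\]
\end{thm}

The lower bound has since been extended to all sub-Riemannian manifolds \cite{MMN}. It is attained on many $2$-step groups, among them those with $d_2\le2$ or $d\le7$ \cite{MM14}, Heisenberg--Reiter groups with suitable sub-Laplacians \cite{Ma}, and M\'etivier groups \cite{MM26a}. Whether it is always attained was settled only recently \cite[Theorems 1.1 and 1.2]{Ya}.

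\begin{thm}[Yang]\label{thm:yang}
The three thresholds coincide on every $2$-step group. There is a $2$-step group with a family of sub-Laplacians whose thresholds exceed $d/2$ and depend on a Diophantine exponent of the coefficients.
\end{thm}

The note \cite{MM26b} also lists a preprint of Mao and Zhang \cite{MZ} on these questions, which was not available to us.

In view of Theorem \ref{thm:yang}, the upper bound in Theorem \ref{thm:MM} cannot be replaced by $d/2$, and one has to ask what the right universal bound is. The proof in \cite{MM16} lowers $Q/2$ by an amount that depends on the degree of an auxiliary polynomial and is never more than $1/2$. To state our answer, define
\begin{equation}\label{eq:gamma}
\gamma(d_1,d_2)=\min\Bigl\{d_2,\ \min_{r,k}\Bigl(r+\max\bigl\{1+\tbinom k2,\ d_2-rk\bigr\}\Bigr)\Bigr\},
\end{equation}
where $r\ge2$ is an even integer, $k\ge0$ is an integer, and $r+k\le d_1$. Let $\gamma(d_2)$ be the same minimum without the condition $r+k\le d_1$.

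\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] For every homogeneous sub-Laplacian on a $2$-step stratified group,
\[
\thr_+(\opL)\le\frac{Q-\gamma(d_1,d_2)}2 .
\]
\item[(ii)] Suppose that $1\le d_2\le\binom{d_1}2$ and $d_2\le\binom{d_1}2-\lfloor d_1/4\rfloor+1$. Then there are a $2$-step group with layers of dimensions $d_1,d_2$ and a sub-Laplacian on it such that
\[
\thr_-(\opL)=\thr(\opL)=\thr_+(\opL)=\frac{Q-\gamma(d_1,d_2)}2 .
\]
\end{enumerate}
\end{thm}

In terms of $d_2=Q-d$ alone, the answer has no exceptions.

\begin{cor}\label{cor:main}
For every $d_2\ge1$, the minimum of $Q-2\thr(\opL)$ over all homogeneous sub-Laplacians on $2$-step groups with second layer of dimension $d_2$ equals $\gamma(d_2)$. Moreover
\[
\gamma(d_2)=\tfrac32\,d_2^{2/3}-d_2^{1/3}+O(1).
\]
\end{cor}

The first values are as follows.
\[
\begin{array}{c|cccccccccc}
d_2&1&2&3&4\text{--}6&7&8\text{--}10&11&12\text{--}16&17\\\hline
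\gamma(d_2)&1&2&3&4&5&6&7&8&9
\end{array}
\]

Formula \eqref{eq:gamma} has a simple heuristic meaning. Suppose that the form $\mu([\cdot,\cdot])$ has rank $r$ and radical $K$ as $\mu$ runs over a cone in $\dsnd$, and let $c=\dim[K,K]$. At time $t$, the part of the Schr\"odinger kernel with frequency within $1/t$ of $\mu$ lies near $tK\times t^2[K,K]$. If a point of this space can be moved in $N$ new directions by varying $\mu$, then the cone contributes $(Q-r-d_2+N)/2$ to the threshold. Counting parameters gives $N\le d_2-1-c$. Less obviously, $N\le rk$, where $k$ is the largest integer with $\binom k2\le c$. The reason is that $k$ vectors of $K$ suffice to describe an open set of points of $K\times[K,K]$, and each of them can leave $K$ in only $r$ directions.

In Section \ref{s:lower} we construct groups on which the smaller of these two bounds for $N$ is attained. The lower bound for their thresholds relies on the nondegenerate critical points found in \cite{MM16}. As in the work on the free group with three generators \cite{MM26b}, we isolate a single Laguerre level.

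In Section \ref{s:upper} we reduce Theorem \ref{thm:main}(i) to an estimate for the volume of a union of convex sets. The use of the Cauchy--Schwarz inequality on a union of regions, and the averaging over dilations in the $L^2$ estimate, appear also in \cite{Ya}, the former for one particular group. For an arbitrary group the small eigenvalues of $\mu([\cdot,\cdot])$ may occur at many scales, and we have no information on the singularities of the sets where they vanish. We deal with this in Section \ref{s:volume} by introducing a quantity for which both bounds on $N$ hold at one scale at a time. Two auxiliary lemmas are proved in Section \ref{s:lemmas}. Theorem \ref{thm:yang} is not used.

One case is left open. When $d_1\ge8$ and $G$ is a quotient of the free group by a central subgroup of dimension at most $\lfloor d_1/4\rfloor-2$, part (i) holds, but we do not claim that it is optimal for the given value of $d_1$.

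\section{The extremal groups}\label{s:lower}

Give $\fst$ the inner product for which the $X_j$ are orthonormal, and define $J_\mu\in\so(\fst)$ by $\langle J_\mu x,x'\rangle=\mu([x,x'])$. The map $\mu\mapsto J_\mu$ identifies $\dsnd$ with a subspace of $\so(\fst)$. Conversely, every nonzero subspace arises from a $2$-step group. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms and for Lebesgue measure, $\|\cdot\|$ for operator norms, and $\Ball$ for the closed unit ball of the Euclidean space at hand. A quantity is \emph{negligible} if it is $O(t^{-m})$ for every $m$.

In exponential coordinates $(x,u)$, let $f^\mu(x)=\int f(x,u)e^{-i\mu(u)}\,du$ and $\vecU=-i\nabla_u$. Then $(\chi(\vecU)f)^\mu=\chi(\mu)f^\mu$ and $(\opL f)^\mu=\opL^\mu f^\mu$, where
\[
\opL^\mu=\sum_jD_j^2,\qquad D=-i\nabla_x+\tfrac12J_\mu x .
\]
Let $\Kern_{F(\opL)}$ be the convolution kernel of $F(\opL)$, and $p_z=\Kern_{e^{-z\opL}}$ for $\Re z>0$. Set $\hT(z)=z/\tan z$ and $\hS(z)=z/\sin z$. Mehler's formula \cite[Proposition 4]{MM16} states that $p_z^\mu(x)=h_z(J_\mu;x)$, where, for a skew-symmetric $J$ on a space of dimension $m$,
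\begin{equation}\label{eq:mehler}
h_z(J;x)=(4\pi z)^{-m/2}\det\nolimits^{1/2}\hS(zJ)\,\exp\Bigl(-\frac1{4z}\langle\hT(zJ)x,x\rangle\Bigr).
\end{equation}
This expression factorizes over $J$-invariant orthogonal decompositions.

We first turn a multiplier theorem into a maximal estimate. A related argument with random signs is used in \cite{Ya}.

\begin{lem}\label{lem:max}
If $\alpha>\thr_-(\opL)$ and $1<q<\infty$, then for all $t\ge1$
\[
\Bigl\|\max_{s\in\Z\cap[0,2t]}|p_{1-is}|\Bigr\|_q\lesssim t^{\alpha+1/2}.
\]
\end{lem}
\begin{proof}
Let $\varepsilon_s=\pm1$ be the Rudin--Shapiro signs \cite{Ru}, so that the polynomial $P(\lambda)=\sum_{0\le s\le2t}\varepsilon_se^{is\lambda}$ satisfies $\|P\|_\infty\lesssim t^{1/2}$. Let $F_\vartheta(\lambda)=e^{-|\lambda|/2}P(\lambda+\vartheta)$. By Bernstein's inequality and interpolation, $\|F_\vartheta\|_{L^\infty_{\alpha',\sloc}}\lesssim t^{\alpha+1/2}$ for $\alpha'<\alpha$. Hence $F_\vartheta(\opL)p_{1/2}=\sum_s\varepsilon_se^{is\vartheta}p_{1-is}$ has $L^q$ norm $O(t^{\alpha+1/2})$. Taking Fourier coefficients in $\vartheta$ gives $|p_{1-is}|\le\frac1{2\pi}\int_0^{2\pi}|F_\vartheta(\opL)p_{1/2}|\,d\vartheta$ for every $s$.
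\end{proof}

\begin{prp}\label{prp:lower}
Let $r\ge2$ be even and $2\le k\le\kappa=d_1-r$. Let $c,N,n$ be integers with
\[
\tbinom k2\le c\le\tbinom\kappa2,\qquad0\le N\le rk,\qquad0\le n\le\tbinom r2-\tfrac r2,
\]
and suppose that $n=0$ if $N<rk$. Then there is a $2$-step group with layers of dimensions $d_1$ and $d_2=1+c+N+n$, and a sub-Laplacian on it, such that $2\thr_-(\opL)\ge\kappa+d_2+N$.
\end{prp}

\begin{proof}
\emph{The group.} Let $\fst=\fr\oplus\fk$ be an orthogonal sum with $\dim\fr=r$ and $\dim\fk=\kappa$, and let $\fk_0\subseteq\fk$ have dimension $k$. We choose three spaces of matrices.

Take $A_0\in\so(\fr)$ with eigenvalues $\pm i(2j-1)$, $j=1,\dots,r/2$. For $A$ near $A_0$, let $ib_j(A)$ be the eigenvalue near $i(2j-1)$ and put $b(A)=\sum_j(2j-1)b_j(A)$. Then
\[
2b(A)=\sum_j(2j-1)^2+\tfrac12|A|^2-\sum_j(b_j(A)-2j+1)^2 .
\]
So the Hessian of $b$ at $A_0$ is positive definite on $\bigcap_j\ker db_j(A_0)$. This space does not contain $A_0$ and has dimension at least $\binom r2-\frac r2$. Let $V'$ be an $n$-dimensional subspace of it, and $V=\R A_0\oplus V'$.

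Next take $W$ of dimension $c$ with $\so(\fk_0)\subseteq W\subseteq\so(\fk)$, and put $\phi(y,\nu)=-\langle\hT(i\nu)y,y\rangle$. By \cite[Proposition 6]{MM16}, applied to the group defined by $W$, there exist $y_0\in\fk$, $\nu_0\in W$ and $v_0\in W^*$ with
\begin{equation}\label{eq:crit}
|\nu_0|<1,\qquad\nabla_\nu\phi(y_0,\nu_0)+v_0=0,\qquad\det\nabla_\nu^2\phi(y_0,\nu_0)\ne0 .
\end{equation}
Define $\Omega\in\so(\fk_0)$ by $v_0(\nu)=\tr(\Omega\nu)$ for $\nu\in\so(\fk_0)$. By the implicit function theorem, the admissible pairs $(y_0,v_0)$ form an open set. We may therefore assume that $\fk_0$ is spanned by $\ran\Omega$ and the orthogonal projection of $y_0$ on $\fk_0$.

Finally, let $\mathcal H$ be the $rk$-dimensional space of linear maps $\theta\colon\fk\to\fr$ that vanish on $\fk_0^\perp$. The symmetric form
\[
\mathfrak q(\theta,\theta')=v_0(\theta^TA_0\theta'+\theta'^TA_0\theta)=2\tr(\Omega\theta^TA_0\theta')
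\]
on $\mathcal H$ has radical $\{\theta:\theta\Omega=0\}$. Let $Y$ be spanned by $N$ elements of a $\mathfrak q$-orthogonal basis of $\mathcal H$. The radical of $\mathfrak q|_Y$ lies in that of $\mathfrak q$, so
\begin{equation}\label{eq:nondeg}
\theta\in Y,\quad\theta y_0=0,\quad\mathfrak q(\theta,Y)=0\quad\Longrightarrow\quad\theta=0 .
\end{equation}
Our group is defined by
\[
\dsnd=\left\{\begin{pmatrix}A&B\\-B^T&\nu\end{pmatrix}:A\in V,\ B\in A_0Y,\ \nu\in W\right\}.
\]
Either $V=\R A_0$ or $Y=\mathcal H$, so $AY=A_0Y$ for all invertible $A\in V$. For $t$ large we can thus use coordinates $(A,\theta,\nu)\in V\times Y\times W$ near $(A_0,0,\nu_0)$, given by
\[
\mu=\mu(A,\theta)+\frac1t\begin{pmatrix}0&0\\0&\nu\end{pmatrix},\qquad
\mu(A,\theta)=\begin{pmatrix}A&A\theta\\\theta^TA&\theta^TA\theta\end{pmatrix}.
\]
The Jacobian is $t^{-c}$ times a smooth nonvanishing function of $A$. The kernel of $\mu(A,\theta)$ is $\{(x',x'')\in\fr\oplus\fk:x'+\theta x''=0\}$. Let $P_\theta$ be the orthogonal projection onto it.

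\emph{The test functions.} Let $P^\mu$ be the spectral projection of $J_\mu$ for the $\kappa$ eigenvalues near $0$. Let $\pm ib_j(\mu)$ be the other eigenvalues, $P_j^\mu$ the projections on the corresponding planes, and $b(\mu)=\sum_j(2j-1)b_j(\mu)$. These depend smoothly on $\mu$. If $L_m$ is the $m$th Laguerre polynomial, then
\[
g_\mu(x)=\prod_jL_{j-1}\bigl(b_j(\mu)|P_j^\mu x|^2/2\bigr)\,e^{-b_j(\mu)|P_j^\mu x|^2/4}
\]
is an eigenfunction, with eigenvalue $b(\mu)$, of the part of $\opL^\mu$ acting on $\ker P^\mu$. Since $g_\mu(0)=1$,
\begin{equation}\label{eq:eigen}
\int_{\ker P^\mu}h_z(J_\mu|_{\ker P^\mu};x)\,g_\mu(x)\,dx=e^{-zb(\mu)} .
\end{equation}

Fix a small $\delta>0$. Let $\chi$ and $\tilde\chi$ be nonnegative smooth functions, supported within distance $\delta$ of $(A_0,0,\nu_0)$ and of $y_0\in\fst$ respectively, and positive at these points. For integers $s\in[t,(1+\delta)t]$, define $\Psi_s$ by
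\[
\Psi_s^\mu(x)=\chi(A,\theta,\nu)\,\tilde\chi\Bigl(\frac{P^\mu x}{2t}\Bigr)\,e^{isb(\mu)}g_\mu(x)\;t^{\kappa/2}h_{1-is}(J_\mu|_{\ran P^\mu};P^\mu x).
\]
Write $x=2ty$, $\tau=s/t$ and $b(A,\theta)=b(\mu(A,\theta))$. With all derivatives in $(A,\theta,\nu)$, we have
\[
P^\mu=P_\theta+O(t^{-1}),\quad tJ_\mu P^\mu=P_\theta\nu P_\theta+O(t^{-1}),\quad b(\mu)=b(A,\theta)+O(t^{-1}).
\]
By \eqref{eq:mehler} it follows that, for bounded $y$,
\begin{gather*}
t^{\kappa/2}h_{1-is}(J_\mu|_{\ran P^\mu};P^\mu x)=a_0e^{it\Phi},\\
\Phi=-\tau^{-1}\langle\hT(i\tau P_\theta\nu P_\theta)P_\theta y,P_\theta y\rangle,
\end{gather*}
where $|a_0|\sim1$ and $a_0$ has bounded derivatives. Plancherel's formula in $u$ and \eqref{eq:eigen} now give
\begin{equation}\label{eq:pairing}
\langle p_{1-is},\Psi_s\rangle\sim t^{\kappa/2-c},\qquad\|\Psi_s\|_2\lesssim t^{\kappa/2}.
\end{equation}
We claim that, for all $\epsilon>0$,
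\begin{equation}\label{eq:sup}
\sup_{(x,u)}\sum_s|\Psi_s(x,u)|\lesssim t^{-c-(c+n)/2-N+N\epsilon}.
\end{equation}
Assuming this, we bound $\sum_s\langle p_{1-is},\Psi_s\rangle$ by H\"older's inequality and Lemma \ref{lem:max}. The $L^{q'}$ norm of $\sum_s|\Psi_s|$ is estimated by interpolation between $L^2$ and $L^\infty$. Letting $q\to1$ and $\epsilon\to0$, we obtain
\[
1+\frac\kappa2-c\le\thr_-(\opL)+\frac12-c-\frac{c+n}2-N,
\]
which is the desired inequality.

\emph{Proof of \eqref{eq:sup}.} Fix $(x,u)$. If $|y-y_0|>2\delta$, then $g_\mu(x)$ is negligible on the support of $\Psi_s^\mu(x)$. So let $|y-y_0|\le2\delta$, and put $v=t^{-2}u|_W\in W^*$. Fourier inversion gives $\Psi_s(x,u)=t^{-c}\int_YI_s(\theta)\,d\theta$, where
\[
I_s(\theta)=\iint e^{i[u(\mu(A,\theta))+sb(A,\theta)]}\,e^{it[\Phi+v(\nu)]}\,a\bigl(A,\theta,\nu,(I-P_\theta)x\bigr)\,dA\,d\nu .
\]
The amplitude $a$ is compactly supported in its first three arguments and is a Schwartz function, uniformly in $s,t,y$. Here we used that $g_\mu(x)$ only depends on $(I-P^\mu)x=(I-P_\theta)x+2t(P_\theta-P^\mu)y$. By \eqref{eq:crit}, $\nabla_\nu\Phi=-v_0+O(\delta)$. Hence $I_s(\theta)$ is negligible unless $|v-v_0|\le C\delta$, which we assume from now on.

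Decompose the integral in $\theta$ smoothly into cubes of side $1/t$ with centres $\theta_l$. For $\theta=\theta_l+\vartheta/t$ we have
\[
u(\mu(A,\theta))=u(\mu(A,\theta_l))+t^{-1}\xi_l(A\vartheta)+v(\vartheta^TA\vartheta),
\]
where $\xi_l(B)=u'(B)+t^2v(\theta_l^TB-B^T\theta_l)$ for $B\in A_0Y$, and $u'$ is the restriction of $u$ to the off-diagonal blocks. Apart from $e^{i\xi_l(A\vartheta)/t}$, all factors of the integrand have bounded derivatives in $\vartheta$. So the contribution of the $l$th cube is negligible for all $s$, unless
\[
|x'+\theta_lx''|\le t^\epsilon\quad\text{and}\quad|\xi_l|\le t^{1+\epsilon}.
\]
If this holds for two indices $l,l'$, then $\theta=\theta_l-\theta_{l'}$ satisfies
\[
|\theta y''|\lesssim t^{\epsilon-1},\qquad|v(\theta^TA_0\theta'+\theta'^TA_0\theta)|\lesssim t^{\epsilon-1}|\theta'|\quad(\theta'\in Y).
\]
For small $\delta$, \eqref{eq:nondeg} then gives $|\theta|\lesssim t^{\epsilon-1}$. Thus only a set of $\theta$ of measure $O(t^{(\epsilon-1)N})$ matters, and it remains to prove that
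\begin{equation}\label{eq:sumI}
\sum_s|I_s(\theta)|\lesssim t^{-(c+n)/2}.
\end{equation}

Write $A=\rho(A_0+A')$ with $A'\in V'$. The first phase in $I_s(\theta)$ equals $\rho\psi_s(A')$, where $\psi_s(A')=u(\mu(A_0+A',\theta))+sb(A_0+A',\theta)$. The first summand of $\psi_s$ is affine. So the derivatives of $\psi_s$ of order at least two are $O(t)$, and $\nabla^2\psi_s\gtrsim t$ on a fixed closed ball $\mathcal O\subseteq V'$ whose interior contains the relevant $A'$. Also, $\nabla_\nu\Phi$ is a bi-Lipschitz function of $\nu$ near $\nu_0$.

Decompose the integral in $(A',\nu)$ smoothly into cubes of side $t^{-1/2}$ with centres $(A_l',\nu_l)$. In the variables $\rho$, $t^{1/2}\rho(A'-A_l')$ and $t^{1/2}(\nu-\nu_l)$, the phase is affine up to a function with bounded derivatives. Therefore, for every $m$, the $l$th cube contributes at most
\[
C_m\,t^{-(c+n)/2}\bigl(1+|\psi_s(A_l')|+t^{-1/2}|\nabla\psi_s(A_l')|+t^{1/2}|\nabla_\nu\Phi(\nu_l)+v|\bigr)^{-m}.
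\]
The points $(t^{-1/2}\nabla\psi_s(A_l'),t^{1/2}\nabla_\nu\Phi(\nu_l))$ are uniformly separated. By convexity, $m_s=\min_{\mathcal O}\psi_s$ satisfies $|m_s|\le|\psi_s(A_l')|+Ct^{-1}|\nabla\psi_s(A_l')|^2$. Summing over $l$ gives $|I_s(\theta)|\lesssim t^{-(c+n)/2}(1+|m_s|)^{-2}$. Since $m_{s+1}-m_s\ge\min b\gtrsim1$, we obtain \eqref{eq:sumI}.
\end{proof}

\begin{cor}\label{cor:lower}
Under the assumptions of Theorem \ref{thm:main}\textup{(ii)}, there are a group with the given dimensions and a sub-Laplacian with $2\thr_-(\opL)\ge Q-\gamma(d_1,d_2)$.
\end{cor}
\begin{proof}
If $\gamma(d_1,d_2)=d_2$, any group will do, by Theorem \ref{thm:MM}. Suppose that $\gamma(d_1,d_2)<d_2$. The inner expression in \eqref{eq:gamma} is $r+d_2-N(r,k)$, where $N(r,k)=\min\{d_2-1-\binom k2,rk\}$. Among its minimizers, choose the one with the smallest $r$ and then the largest $k$. Put $N=N(r,k)$ and $E=d_2-1-\binom k2-N\ge0$. We have $N>r$, so $k\ge2$. It suffices to find admissible $c,n$ in Proposition \ref{prp:lower} with $c+n=\binom k2+E$.

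If $E=0$, take $c=\binom k2$ and $n=0$. If $E>0$, then $N=rk$. If moreover $k<d_1-r$, then $N(r,k+1)<rk$, which means $E<k$. In that case take $c=\binom k2+E$ and $n=0$.

If $E>0$ and $k=d_1-r$, take $c=\binom k2$ and $n=E=d_2-1-\binom{d_1}2+\binom r2$. This is admissible unless $d_2\ge\binom{d_1}2-\frac r2+2$. Assume this inequality. Then $r\ge4$ and
\[
d_2-1-\tbinom{k+2}2-(r-2)(k+2)=d_2-1-\tbinom{d_1}2+\tbinom{r-2}2\ge0,
\]
so $N(r-2,k+2)=(r-2)(k+2)$. The minimality of $r$ gives $k\ge r$. Hence $r/2\le\lfloor d_1/4\rfloor$, and the assumed inequality contradicts the hypothesis on $d_2$.
\end{proof}

\section{Reduction of the sufficient condition to a volume estimate}\label{s:upper}

From now on $G$ and $\opL$ are arbitrary. Let $r_0\ge2$ be the least rank of $J_\mu$ for $\mu\ne0$. Define $\gamma_G$ as in \eqref{eq:gamma}, with the additional restriction $r\ge r_0$. Thus $\gamma(d_1,d_2)\le\gamma_G\le d_2$.

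For $t\ge1$ and $\mu\in\dsnd$, let $\Lambda=t^{-1}+J_\mu$ and define a norm on $\dsnd$ by
\[
\|\omega\|_{\mu,t}=\inf\{\|S\|+\|S'\|:S,S'\in\mathrm{End}(\fst),\ J_\omega=\Lambda S+S'\Lambda\}.
\]
Note that $\|J_\omega\|/\|\Lambda\|\le\|\omega\|_{\mu,t}\le t\|J_\omega\|$. Set
\[
\cB_t(\mu)=\{(x,u):|\Lambda x|\le1,\ |\omega(u)|\le\|\omega\|_{\mu,t}\text{ for all }\omega\in\dsnd\},
\]
and $\cB_t(A)=\bigcup_{\mu\in A}\cB_t(\mu)$ for $A\subseteq\dsnd$. All these sets lie in a ball of radius $O(t)$.

\begin{lem}\label{lem:loc}
Let $\varphi\in C_c^\infty(\dsnd)$ and $\epsilon>0$. For $\|J_{\mu_0}\|\le8$, $h\in[1,2]$ and $|s|\le t$, put $\psi=\varphi(t(h\vecU-\mu_0))p_1$. Then the $L^1$ norm of $e^{-is\opL}\psi$ outside
\[
\{(t^\epsilon x,t^{1+\epsilon}u):(x,u)\in\cB_t(\mu_0)\}
\]
is negligible, uniformly in $\mu_0,h,s$.
\end{lem}
\begin{proof}
After the partial Fourier transform, multiplication by $\omega(u)$ becomes the derivative $i\partial_\omega$ in $\mu$. With $J=J_\mu$, one computes
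\[
i[\opL,D]=2JD,\qquad i[\opL,x]=2D,\qquad i[\opL,\omega(u)]=\langle J_\omega x,D\rangle .
\]
The group $e^{is\opL}$ acts smoothly on the Schwartz space, by Hulanicki's theorem \cite{Hu}. So we can solve these equations for the conjugates $Z(s)=e^{is\opL}Ze^{-is\opL}$. We find $D(s)=e^{2sJ}D$ and
\begin{gather*}
x(s)=x+2\int_0^se^{2\tau J}\,d\tau\,D,\\
\omega(u)(s)=\omega(u)+\int_0^s\langle e^{-2\tau J}J_\omega x,D\rangle\,d\tau+2\langle\mathsf A_\omega D,D\rangle,
\end{gather*}
where $\mathsf A_\omega=\int_0^s\int_0^\tau e^{-2\tau J}J_\omega e^{2\tau'J}\,d\tau'\,d\tau$.

Let $\Lambda=t^{-1}+J_{\mu_0}$ and $\mu'=t(h\mu-\mu_0)$, and allow $\mu'$ to range over a bounded set of \emph{complex} vectors. Then $\|e^{2\tau J}\|\lesssim1$ for $|\tau|\le t$, and $\Lambda=hJ+O(t^{-1})$. Hence $\Lambda\int_0^se^{2\tau J}\,d\tau=O(1)$. If $\|\omega\|_{\mu_0,t}\le1$, then $|\omega|\lesssim1$ and $J_\omega=JS+S'J+O(t^{-1})$ with $S,S'$ bounded. Integrating the first term in $\tau$ and the second in $\tau'$ shows that $\mathsf A_\omega=O(t)$. By Cauchy's estimates, the same bounds hold for all derivatives in $\mu'$.

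Now let $Z$ be a component of $\Lambda x$, or $Z=t^{-1}\omega(u)$ with $\|\omega\|_{\mu_0,t}\le1$. We have shown that $Z(s)$ is a differential operator in $(x,\mu')$ whose coefficients are polynomial in $x$ and bounded in $\mu'$, together with their derivatives, on the support of $\varphi$. Since $\psi^\mu(x)=\varphi(\mu')p_1^\mu(x)$ is uniformly Schwartz in $(x,\mu')$,
\[
\|Z^me^{-is\opL}\psi\|_2=\|Z(s)^m\psi\|_2\lesssim_m1\qquad(m\in\N).
\]
Let $\mathcal N$ be the norm with unit ball $\{(x,tu):(x,u)\in\cB_t(\mu_0)\}$. By John's theorem, $\mathcal N$ is comparable to the maximum of $d$ of the functions $|Z|$. So $\|\mathcal N^me^{-is\opL}\psi\|_2\lesssim_m1$. The unit ball of $\mathcal N$ has volume $O(t^Q)$, and the Cauchy--Schwarz inequality on $\{\mathcal N>t^\epsilon\}$ completes the proof.
\end{proof}

The next estimate is the main point. It is proved in Section \ref{s:volume}.

\begin{prp}\label{prp:volume}
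For $\epsilon>0$ and $t\in2^\N$, the set $\{\mu:\|J_\mu\|\le8\}$ has a countable partition $\mathcal A_t$ into semialgebraic sets such that
\[
\sum_{A\in\mathcal A_t}|A|^{1/2}\,|\cB_t(A)|^{1/2}\lesssim_\epsilon t^{(d-\gamma_G)/2+\epsilon}.
\]
\end{prp}

\begin{thm}\label{thm:upper}
If $\alpha>(Q-\gamma_G)/2$ and $F$ is supported in $[-1,1]$, then $\|\Kern_{F(\opL)}\|_1\lesssim\|F\|_{L^2_\alpha}$. In particular $\thr_+(\opL)\le(Q-\gamma_G)/2$.
\end{thm}
\begin{proof}
Write $e^\lambda F(\lambda)=\sum_{t\in2^\N}f_t(\lambda)$, where $\hat f_t$ is supported in $[-t,t]$ and $\|f_t\|_2\lesssim t^{-\alpha}\|F\|_{L^2_\alpha}$. Let $\chi_0\in C_c^\infty(\dsnd)$ be $1$ for $\|J_\mu\|\le1$ and $0$ for $\|J_\mu\|\ge2$. Since $\opL^\mu\ge\|J_\mu\|$, we have $\Kern_{F(\opL)}=\chi_0(\vecU)\sum_tf_t(\opL)p_1$.

Take a smooth $\varphi\ge0$ with integral $1$, supported where $\|J_\mu\|\le1$. For $A\in\mathcal A_t$ set
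\[
\chi_A^\flat(\mu)=\int_At^{d_2}\varphi(t(\mu-\mu_0))\,d\mu_0,\qquad\chi_A(\mu)=\int_1^2\chi_A^\flat(h\mu)\,dh .
\]
Then $0\le\chi_A\le1$, and $\sum_A\chi_A=1$ on the support of $\chi_0$. As $\chi_0(\vecU)$ is bounded on $L^1$,
\begin{equation}\label{eq:sum}
\|\Kern_{F(\opL)}\|_1\lesssim\sum_t\sum_{A\in\mathcal A_t}\|K_{t,A}\|_1,\qquad K_{t,A}=\chi_A(\vecU)f_t(\opL)p_1 .
\end{equation}

Let $\sigma$ be the joint Plancherel measure of $(\opL,\vecU)$, so that $e^{-2\lambda}d\sigma(\lambda,\mu)$ is the spectral measure of $p_1$. It is homogeneous of degree $Q/2$ under $(\lambda,\mu)\mapsto(h\lambda,h\mu)$. By \eqref{eq:mehler}, for $\tau>0$,
\[
\int\chi_A^\flat(\mu)e^{-\tau\lambda}\,d\sigma=(2\pi)^{-d_2}\int\chi_A^\flat(\mu)\,p_\tau^\mu(0)\,d\mu\lesssim\tau^{-d_1/2}|A| .
\]
Using $\chi_A^2\le\chi_A$ and the homogeneity of $\sigma$, we get
\[
\|K_{t,A}\|_2^2\le\int\chi_A^\flat(\mu)\,e^{-\lambda}\int_1^2|f_t(\lambda/h)|^2\,dh\,d\sigma .
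\]
For $0<\epsilon<1$, the inner integral is $\lesssim\min\{t,\lambda^{-1}\}\|f_t\|_2^2\le t^\epsilon\lambda^{\epsilon-1}\|f_t\|_2^2$. Moreover $\lambda^{\epsilon-1}=C_\epsilon\int_0^\infty\tau^{-\epsilon}e^{-\tau\lambda}\,d\tau$, and $\tau^{-\epsilon}(1+\tau)^{-d_1/2}$ is integrable because $d_1\ge2$. Therefore
\[
\|K_{t,A}\|_2^2\lesssim t^\epsilon|A|\,\|f_t\|_2^2 .
\]

On the other hand, $K_{t,A}$ is a superposition of the functions in Lemma \ref{lem:loc}, with $\mu_0\in A$ and total mass $\lesssim t^{d_2}|A|\,\|\hat f_t\|_1$. So its $L^1$ norm outside a set of measure $t^{d_2+d\epsilon}|\cB_t(A)|$ is a negligible multiple of $|A|\,\|f_t\|_2$. The Cauchy--Schwarz inequality and Proposition \ref{prp:volume} give
\[
\sum_{A\in\mathcal A_t}\|K_{t,A}\|_1\lesssim t^{(d_2+d-\gamma_G)/2+C\epsilon}\|f_t\|_2 .
\]
Since $d_2+d=Q$, the series \eqref{eq:sum} converges for small $\epsilon$. The statement on $\thr_+(\opL)$ follows because $\|\Kern_{F(t\opL)}\|_1$ does not depend on $t$.
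\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:upper}, Corollary \ref{cor:lower} and Theorem \ref{thm:MM}. The restriction $r\ge r_0$ also gives a criterion for the lower bound in Theorem \ref{thm:MM} to be attained.

\begin{cor}
If $J_\mu$ has rank at least $d_2-2$ for all $\mu\ne0$, then $\thr(\opL)=d/2$.
\end{cor}
\begin{proof}
The inner expression in \eqref{eq:gamma} is at least $d_2$ for $k\le1$, and at least $r_0+2$ for $k\ge2$. Hence $\gamma_G=d_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first assertion follows from Theorem \ref{thm:main} by taking $d_1$ large. For the second, let $w(k)=1+(d_2-1)/k+(k-1)^2/2$. For $k\ge1$, the maximum in \eqref{eq:gamma} is at least the average of its two entries with weights $1-1/k$ and $1/k$. So the inner expression is at least $w(k)$. If $\binom k2<d_2-1$ and $r$ is the least even integer with $rk\ge d_2-1-\binom k2$, then it is at most $w(k)+2$. Now $w''\ge1$, and both $w'$ and $w''$ are $O(1)$ within distance $1$ of $d_2^{1/3}$ when $d_2$ is large. Hence $\gamma(d_2)=w(d_2^{1/3})+O(1)$.
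\end{proof}

\section{Sums of commutators and semialgebraic images}\label{s:lemmas}

The first lemma is the source of the exponent $2/3$. Its proof is a dimension count of the kind familiar for secant varieties \cite{Za}. The analogous problem of writing elements of a derived subgroup with few commutators is classical for finite groups; see \cite{Gu}.

\begin{lem}\label{lem:comm}
Let $K$ be a Euclidean space, $\cZ\subseteq\bigwedge^2K$ a subspace of dimension $c$, and $\pi$ the orthogonal projection onto $\cZ$. Let $k$ be the largest integer with $k\le\dim K$ and $\binom k2\le c$. Let $\mathcal S$ be the set of pairs $(v,\alpha)$ such that $|v|,|\alpha|\le1$ and $v\in U$, $\alpha\in\bigwedge^2U$ for some subspace $U\subseteq K$ of dimension at most $k$. Then every polynomial $f$ on $K\times\cZ$ satisfies
\[
\sup_\Ball|f|\le C\sup_{(v,\alpha)\in\mathcal S}|f(v,\pi\alpha)|,
\]
where $C$ depends only on $\dim K$ and on a bound for the degree of $f$.
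\end{lem}
\begin{proof}
The case $c=0$ is trivial, so let $c\ge1$. We first show that the set $\{(v,\pi\alpha):(v,\alpha)\in\mathcal S\}$ has nonempty interior.

Write $[v,w]=\pi(v\wedge w)$. Let $c_i$ be the maximal dimension of $[v_1,K]+\dots+[v_i,K]$, which is attained for generic $v_1,\dots,v_i$. Put $c_0=0$ and $\delta_i=c_i-c_{i-1}$. Suppose that $c_{i-1}<c$. Take generic $v_1,\dots,v_{i+1}$ and work modulo $\sum_{l<i}[v_l,K]$. The bracket is not identically zero in this quotient, so we may assume that $[v_i,v_{i+1}]\ne0$ there. The images of $[v_i,K]$ and $[v_{i+1},K]$ both have dimension $\delta_i$, and both contain $[v_i,v_{i+1}]$. Hence $\delta_i\ge1$ and $\delta_{i+1}\le\delta_i-1$. If $m$ is the least index with $c_m=c$, it follows that $c=\delta_1+\dots+\delta_m\ge\binom{m+1}2$. Thus $m\le k-1$, and $\sum_{i<k}[v_i,K]=\cZ$ for generic $v_i$.

Consider the map $(v_1,\dots,v_k)\mapsto(v,\pi\alpha)$, where $\alpha=\sum_{2i\le k}v_{2i-1}\wedge v_{2i}$, and $v=v_k$ if $k$ is odd, $v=v_{k-1}$ if $k$ is even. In both cases, varying the $v_i$ other than $v$ moves $\pi\alpha$ in all directions of $\sum_{i<k}[v_i,K]=\cZ$. So the map is a submersion at generic points, which can be taken near $0$. This proves the claim.

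If the inequality failed, there would be projections $\pi_n$ of rank $c$ and polynomials $f_n(v,\pi_n\alpha)$ of bounded degree, with supremum $1$ on the unit ball and tending to $0$ on $\mathcal S$. A subsequence would converge to a nonzero polynomial $f(v,\pi\alpha)$ vanishing on $\mathcal S$, where $\pi$ is a projection of rank $c$. This contradicts the claim.
\end{proof}

The second lemma is a standard type of volume bound in tame geometry; compare \cite{YC}. The complexity of a semialgebraic set or map is a bound for the number of variables, and for the number and degrees of the polynomials that define it.

\begin{lem}\label{lem:tame}
Let $\Gamma\colon\R^p\to\R^q$ and $\Psi\colon\R^p\to\R^m$ be smooth semialgebraic maps, and let $X\subseteq\R^p$ be semialgebraic. If $\Gamma$ is an immersion and $|\Gamma|\le C_0$ on $X$, then
\[
|\Psi(X)|\le C\sup_{y\in X}\bigl|d\Psi_y\{\omega:|d\Gamma_y\omega|\le1\}\bigr|,
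\]
where $C$ depends only on $C_0$ and the complexities of $\Gamma,\Psi,X$.
\end{lem}
\begin{proof}
We use definable choice, uniform finiteness and $C^1$ cell decomposition \cite[Chapters 3, 6 and 7]{vdD}. There is a semialgebraic right inverse $\sigma\colon\Psi(X)\to X$ of $\Psi$, of bounded complexity, which is $C^1$ on an open set $O$ of full measure. Put $\Xi=\Gamma\circ\sigma$. Any $m$ components of $\Xi$ form a bounded map $O\to\R^m$ whose fibres have boundedly many isolated points. By the area formula, its Jacobian has bounded integral. By the Cauchy--Binet formula, $\int_O\det(d\Xi^*d\Xi)^{1/2}\lesssim1$. The ellipsoid $\{v:|d\Xi\,v|\le1\}$ has volume $|\Ball|\det(d\Xi^*d\Xi)^{-1/2}$. Since $v=d\Psi(d\sigma\,v)$, it is contained in one of the sets on the right-hand side. The lemma follows.
\end{proof}

\section{Proof of the volume estimate}\label{s:volume}

Let $\Sigma=\{\mu:1<\|J_\mu\|\le2\}$. It suffices to prove the estimate of Proposition \ref{prp:volume} for a partition of $\Sigma$. Indeed, $\cB_t(\rho\mu)=\rho^{-1}\cB_{\rho t}(\mu)$. So for dyadic $\rho\in[1/t,4]$, the shell $\rho\Sigma$ then contributes at most a multiple of
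\[
\rho^{-d_1/2}(\rho t)^{(d-\gamma_G)/2+\epsilon}=t^{d_1/2}(\rho t)^{(d_2-\gamma_G)/2+\epsilon},
\]
while the remaining set $\{\|J_\mu\|\le1/t\}$ contributes $O(t^{d_1/2})$. These bounds sum correctly, since $\gamma_G\le d_2$.

Fix a large integer $\ell$, and put $M=t^{1/\ell}$ and $\lambda_j=M^{-j}$ for $0\le j\le\ell$. Constants may depend on $\ell$, but not on $t$ or on $\mu\in\Sigma$. For convex sets, $\sim$ means that each is contained in a bounded dilate of the other. The estimate is trivial for bounded $t$. So we may assume that, for all $\mu\in\Sigma$, at least $r_0$ eigenvalues of $J_\mu$ have modulus greater than $\lambda_1$.

Define
\[
R_j=(\lambda_j+J_\mu)^{-1},\qquad C_j=\lambda_jR_j .
\]
Then $\|C_j\|\le1$ and $\partial_\omega C_j=-\lambda_j^{-1}C_jJ_\omega C_j$. Let $ib_l$ be the eigenvalues of $J_\mu$, and $\omega_{ll'}$ the entries of $J_\omega$ in a complex orthonormal eigenbasis. The entries of $\partial_\omega C_j$ have modulus
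\begin{equation}\label{eq:entries}
\frac{\lambda_j|\omega_{ll'}|}{|\lambda_j+ib_l|\,|\lambda_j+ib_{l'}|}.
\end{equation}
Define linear maps $P_j=P_j(\mu)\colon\mathrm{End}(\fst)^{j+1}\to\snd$ by
\[
P_ja=\nabla_\mu\sum_{i\le j}\langle a_i,C_i\rangle .
\]
With the convention $\langle v\otimes w,C\rangle=\langle Cv,w\rangle$, we have
\begin{equation}\label{eq:gen}
\nabla_\mu\langle v\otimes w,C_i\rangle=-\lambda_i^{-1}[C_iv,C_i^Tw].
\end{equation}
The ellipsoid $\cU_j=P_j\Ball$ has support function $\omega\mapsto(\sum_{i\le j}|\partial_\omega C_i|^2)^{1/2}$. Thus the $P_j$ are surjective, $\cU_0\sim\Ball$ and $\cU_{j-1}\subseteq\cU_j$. Put $\cX_j=R_j\Ball\times\cU_j$. Then
\begin{equation}\label{eq:boxes}
\cB_t(\mu)\subseteq CM\,\cX_\ell .
\end{equation}
To see this, let $\Lambda_{ll'}$ be the larger of $|\lambda_\ell+ib_l|$ and $|\lambda_\ell+ib_{l'}|$. Assigning each entry of $J_\omega$ to $\Lambda S$ or to $S'\Lambda$ accordingly, and taking real parts, gives $\|\omega\|_{\mu,t}\lesssim\max_{l,l'}|\omega_{ll'}|/\Lambda_{ll'}$. If $j$ is chosen with $\lambda_j\le\Lambda_{ll'}\le3M\lambda_j$, then \eqref{eq:entries} is $\gtrsim|\omega_{ll'}|/(M\Lambda_{ll'})$. This proves \eqref{eq:boxes}.

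Let $\Pi_j=I-P_j^*(P_jP_j^*)^{-1}P_j$ be the orthogonal projection onto $\ker P_j$, and set
\[
\Gamma=(C_0,\dots,C_\ell,\Pi_0,\dots,\Pi_\ell),\qquad\cT=\{\omega\in\dsnd:|\partial_\omega\Gamma|\le1\}.
\]
As a function of $\mu\in\dsnd$, $\Gamma$ is a bounded rational immersion, of complexity independent of $t$. We have $|\omega(u)|\le1$ for $\omega\in\cT$ and $u\in\cU_\ell$; in particular $\cT\subseteq C\Ball$.

Let $H_j(a)\colon\dsnd\to\snd$ be the map $\omega\mapsto(\partial_\omega P_j)a$. It is a Hessian, hence symmetric. Differentiating $P_j\Pi_j=0$ shows that
\begin{equation}\label{eq:key}
P_ja=0\quad\Longrightarrow\quad H_j(a)\cT\subseteq|a|\,\cU_j .
\end{equation}
This is the reason for including the $\Pi_j$ in $\Gamma$.

Give $\fst\oplus\dsnd$ the Euclidean norm $(|v|^2+|\partial_\omega\Gamma|^2)^{1/2}$, with unit ball $\Ball_*$. For a linear map $Z\colon\fst\oplus\dsnd\to\snd$, put
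\[
\cD_j(Z)=|\cU_j+Z\Ball_*|\,/\,|\cU_j| .
\]
If $\snd$ is given the Euclidean norm with unit ball $\cU_j$, then $\cD_j(Z)\sim\det(I+Z^*Z)^{1/2}$. This is comparable to the largest modulus of a minor of $Z$ in orthonormal bases, the empty minor $1$ included. Consequently $\cD_j(Z)\lesssim\cD_{j-1}(Z)$. Also, $\cD_j(Z)$ changes by a bounded factor if $Z$ is multiplied by a fixed positive constant, or is modified by a map that sends $\Ball_*$ into $C\cU_j$. Finally define
\begin{gather*}
Z_j(x,a)(v,\omega)=[x,v]+H_j(a)\omega,\\
\Delta_j=\sup\{\cD_j(Z_j(x,a)):x\in R_j\Ball,\ |a|\le1\}.
\end{gather*}
Note that $\Delta_0\sim1$.

\begin{lem}\label{lem:jac}
The sets $A_m=\{\mu\in\Sigma:2^{-m-1}<|\cT|\le2^{-m}\}$, $m\in\Z$, satisfy
\[
|A_m|\lesssim2^{-m},\qquad|A_m|\,|\cB_t(A_m)|\lesssim M^d\sup_{\mu\in\Sigma}\Delta_\ell\det R_\ell .
\]
\end{lem}
\begin{proof}
The $A_m$ are semialgebraic of bounded complexity, so the first estimate is Lemma \ref{lem:tame} with $\Psi$ the identity. For the second, apply that lemma to $X=A_m\times\Ball\times\Ball$, the immersion $(\Gamma(\mu),\xi,a)$, and $\Psi(\mu,\xi,a)=(R_\ell\xi,P_\ell a)$. By \eqref{eq:boxes}, it suffices to show that at each point of $X$
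\begin{equation}\label{eq:jac}
|\cT|\,|d\Psi(\cT\times\Ball\times\Ball)|\lesssim\Delta_\ell\det R_\ell .
\end{equation}
Put $x=R_\ell\xi$, $H=H_\ell(a)$ and $Y\omega=J_\omega x$. Then
\[
d\Psi(\omega,\xi',a')=\bigl(R_\ell(\xi'-Y\omega),\ P_\ell a'+H\omega\bigr).
\]
Use coordinates on $\dsnd$ in which $\cT$ is the unit ball, and the dual coordinates on $\snd$. This does not change the left-hand side of \eqref{eq:jac}, and now $\cU_\ell\subseteq\Ball$. Hence the left-hand side is at most a multiple of
\[
\det R_\ell\cdot\det(I+Y^*Y+H^*H)^{1/2}.
\]
Since $Y^*v=[x,v]$ and $H$ is symmetric, $Y^*Y+H^*H=ZZ^*$ with $Z=Z_\ell(x,a)$. Finally $\det(I+ZZ^*)^{1/2}=\det(I+Z^*Z)^{1/2}\lesssim\cD_\ell(Z)$, because $\cU_\ell\subseteq\Ball$.
\end{proof}

For the rest of the argument $\mu\in\Sigma$ is fixed. We bound $\Delta_j/\Delta_{j-1}$ in two ways, which correspond to the two bounds for $N$ in the introduction.

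\begin{lem}\label{lem:first}
For $1\le j\le\ell$, we have $\Delta_j\lesssim M^{d_2-1}\dfrac{|\cU_{j-1}|}{|\cU_j|}\,\Delta_{j-1}$.
\end{lem}
\begin{proof}
The matrix $E=M^{-1}+(1-M^{-1})C_j$ commutes with $J_\mu$ and satisfies
\[
R_j=MR_{j-1}E,\qquad C_j=C_{j-1}E,\qquad\|E\|\le1,\qquad|\partial_\omega E|\le1\quad(\omega\in\cT).
\]
Let $x\in R_j\Ball$ and $|a|\le1$. Then $x/M\in R_{j-1}\Ball$. By \eqref{eq:gen}, identically in $\mu$, we have $P_ja=MP_{j-1}a'$, where $a'=a'(\mu)$ is obtained by replacing each term $v\otimes w$ of $a_j$ by the term $Ev\otimes E^Tw$ at level $j-1$, and dividing the other components by $M$. Both $a'$ and $\partial_\omega a'$, for $\omega\in\cT$, are bounded. Differentiating gives $H_j(a)\omega=MH_{j-1}(a')\omega+MP_{j-1}\partial_\omega a'$. Therefore
\[
\cW:=\cU_j+Z_j(x,a)\Ball_*\subseteq CM\cW',\qquad\cW':=\cU_{j-1}+Z_{j-1}(x/M,a')\Ball_* .
\]

Next we check that the linear form $\mu$ is bounded on $\cW$. We have $\mu([x,v])=\langle J_\mu x,v\rangle$ and $|J_\mu x|\le1$. Since $(\mu\cdot\nabla_\mu)C_i=C_i^2-C_i$,
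\[
\mu(P_ja)=\sum_{i\le j}\langle a_i,C_i^2-C_i\rangle,
\]
so $\mu$ is bounded on $\cU_j$. Differentiating this identity along $\omega\in\cT$ gives $\mu(H_j(a)\omega)+\omega(P_ja)=O(1)$, and $|\omega(P_ja)|\le1$.

On the other hand, $\cW'\supseteq\cU_0$ contains a vector at which $\mu\gtrsim1$. Among parallel sections of a symmetric convex body, the central one is the largest. Hence $|\cW|\lesssim M^{d_2-1}|\cW'|\lesssim M^{d_2-1}|\cU_{j-1}|\Delta_{j-1}$.
\end{proof}

Let $K_j\subseteq\fst$ be the spectral subspace of $J_\mu$ for the eigenvalues of modulus at most $\lambda_j$. Let $\beta\colon\bigwedge^2\fst\to\snd$ be the bracket. For $q=(v,\alpha)\in K_j\times\bigwedge^2K_j$, write $\hat q=\lambda_j^{-1}(v,\beta\alpha)$.

\begin{lem}\label{lem:regular}
For all $j\in\{1,\dots,\ell\}$, with at most $d^2$ exceptions, the spaces $K_j$ and $K_{j-1}$ coincide. Calling them $K$, there is moreover a subspace $\cZ\subseteq\bigwedge^2K$, of some dimension $c$, such that:
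\begin{enumerate}
\item[(a)] $\det R_j\sim M^{\dim K}\det R_{j-1}$ and $|\cU_j|\sim M^c|\cU_{j-1}|$;
\item[(b)] $\cX_j\sim\cX_{j-1}+\{\hat q:|q|\le1\}$, and $M^{-1}\hat q\in C\cX_{j-1}$ for $|q|\le1$;
\item[(c)] $\lambda_j^{-1}\beta\alpha\in\cU_{j-1}$ whenever $\alpha\in\bigwedge^2K$ is orthogonal to $\cZ$ and $|\alpha|\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
There are at most $d_1/2$ indices with $K_j\ne K_{j-1}$. Suppose that $K_j=K_{j-1}=K$. Then $R_j\sim\lambda_j^{-1}$ and $R_{j-1}\sim\lambda_{j-1}^{-1}$ in modulus on $K$, while the moduli of $R_j$ and $R_{j-1}$ are comparable on $K^\perp$. This gives the statements on $R_j$ in (a) and (b).

If the $l$th and $l'$th eigenvectors both belong to the complexification of $K$, then \eqref{eq:entries} is comparable to $|\omega_{ll'}|/\lambda_j$, and similarly for $j-1$. Otherwise \eqref{eq:entries} is at most a constant times the same expression for $j-1$, because $\lambda/|\lambda+ib|$ increases with $\lambda$. With $\mathcal G=\beta(\Ball\cap\bigwedge^2K)$, comparison of support functions gives
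\[
\cU_j\sim\cU_{j-1}+\lambda_j^{-1}\mathcal G,\qquad\lambda_{j-1}^{-1}\mathcal G\subseteq C\cU_{j-1}.
\]
This proves (b).

Now let $j_0\le j\le j_1$ be a maximal interval, with $j_0<j_1$, on which $K_j=K$ is constant. There are at most $d_1/2+1$ such intervals. On this interval $\cU_j\sim\cU_{j_0}+\lambda_j^{-1}\mathcal G$. Let $\sigma_i$ be the singular values of $\beta\colon\bigwedge^2K\to\snd$, when $\snd$ has unit ball $\cU_{j_0}$. Then $|\cU_j|\sim|\cU_{j_0}|\prod_i\max\{1,\sigma_i/\lambda_j\}$. At most $d_2$ of the $\sigma_i$ are nonzero. So, except for at most $d_2$ indices $j\in(j_0,j_1]$, no $\sigma_i$ lies in $(\lambda_j,\lambda_{j-1})$. For such $j$, let $\cZ$ be spanned by the singular vectors with $\sigma_i\ge\lambda_{j-1}$. Then (a) and (c) hold.
\end{proof}

\begin{lem}\label{lem:second}
Let $j$ be as in Lemma \ref{lem:regular}, let $r=d_1-\dim K$, and let $k$ be the largest integer with $k\le\dim K$ and $\binom k2\le c$. Then $\Delta_j\lesssim M^{rk}\Delta_{j-1}$.
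\end{lem}
\begin{proof}
For $p=(x,u)$, put $Z(p)=Z_j(x,P_j^*(P_jP_j^*)^{-1}u)$. This depends linearly on $p$. By \eqref{eq:key}, if $|a|\lesssim1$, then $Z_j(x,a)-Z(x,P_ja)$ maps $\Ball_*$ into $C\cU_j$. It follows that
\[
\Delta_j\sim\sup_{p\in\cX_j}\cD_j(Z(p)).
\]
Taking $a$ with last component zero, we also see that
\begin{equation}\label{eq:previous}
\cD_j(Z(p'))\lesssim\Delta_{j-1}\qquad\text{for }p'\in C\cX_{j-1}.
\end{equation}

Let $q=(v,\alpha)$ belong to the set $\mathcal S$ of Lemma \ref{lem:comm}, with associated subspace $U\subseteq K$. Write $\alpha$ as a sum of boundedly many terms $v_i\wedge w_i$, with $v_i,w_i\in U\cap\Ball$. The inverses of $C_j$ and $C_j^T$ are bounded on $K$. So the vectors $\tilde v_i=C_j^{-1}v_i$ and $\tilde w_i=(C_j^T)^{-1}w_i$ are bounded. Let $a=(0,\dots,0,-\sum_i\tilde v_i\otimes\tilde w_i)$, regarded as a constant. By \eqref{eq:gen}, $P_ja=\lambda_j^{-1}\beta\alpha$ at our point $\mu$, and
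\[
H_j(a)\omega=\lambda_j^{-1}\sum_i\bigl([(\partial_\omega C_j)\tilde v_i,w_i]+[v_i,(\partial_\omega C_j^T)\tilde w_i]\bigr).
\]
Thus $Z_j(\lambda_j^{-1}v,a)$ is a sum of boundedly many maps $\lambda_j^{-1}[w,X(\cdot)]$, where $w\in U\cap\Ball$ and $X\colon\fst\oplus\dsnd\to\fst$ is linear and bounded on $\Ball_*$. Split each $X$ into its components in $K$ and $K^\perp$. The first components give a map sending $\Ball_*$ into $C\cU_j$, by Lemma \ref{lem:regular}(b). The second give a map with range in the span of $[U,K^\perp]$. We conclude that
\[
Z(\hat q)=Z'+Z'',\qquad\operatorname{rank}Z'\le rk,\qquad Z''\Ball_*\subseteq C\cU_j .
\]

Let $p'\in C\cX_{j-1}$. Each minor of $Z(p')+zZ'$ is a polynomial in $z$ of degree at most $rk$. For $|z|\le1/M$ it is $O(\Delta_{j-1})$, by \eqref{eq:previous} and Lemma \ref{lem:regular}(b). Hence it is $O(M^{rk}\Delta_{j-1})$ at $z=1$, and so
\begin{equation}\label{eq:lowrank}
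\cD_j(Z(p'+\hat q))\lesssim M^{rk}\Delta_{j-1}\qquad\text{for }p'\in C\cX_{j-1},\ q\in\mathcal S .
\end{equation}

By Lemma \ref{lem:regular}(c), replacing $q=(v,\alpha)$ by $(v,\pi\alpha)$ changes $\hat q$ by an element of $\cX_{j-1}$. So \eqref{eq:lowrank} also holds for $q=(v,\pi\alpha)$ with $(v,\alpha)\in\mathcal S$. For fixed $p'$, each minor of $Z(p'+\hat q)$ is a polynomial of degree at most $d_2$ in $q\in K\times\cZ$. Lemma \ref{lem:comm} therefore extends \eqref{eq:lowrank} to all $q$ in a bounded subset of $K\times\cZ$. By Lemma \ref{lem:regular}(b) and (c), the resulting points $p'+\hat q$ cover $\cX_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:volume}]
Let $j$ be as in Lemma \ref{lem:regular}, with $r,c,k$ as above. Then $r$ is even, $r\ge r_0$, $r+k\le d_1$ and $c\ge\binom k2$. By Lemmas \ref{lem:first}, \ref{lem:regular} and \ref{lem:second},
\[
\frac{\Delta_j\det R_j}{\Delta_{j-1}\det R_{j-1}}\lesssim M^{d_1-r+\min\{d_2-1-c,\,rk\}}=M^{d-r-\max\{1+c,\,d_2-rk\}}\le M^{d-\gamma_G}.
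\]
For the at most $d^2$ exceptional indices, the same ratio is $O(M^d)$, by Lemma \ref{lem:first} and the inequality $\det R_j\le M^{d_1}\det R_{j-1}$. Multiplying over $j$ gives, uniformly in $\mu\in\Sigma$,
\[
\Delta_\ell\det R_\ell\lesssim t^{d-\gamma_G}M^{d^3}.
\]
Since $|\cB_t(\Sigma)|\lesssim t^d$, Lemma \ref{lem:jac} yields
\[
|A_m|\,|\cB_t(A_m)|\lesssim\min\bigl\{t^{d-\gamma_G+(d+d^3)/\ell},\ 2^{-m}t^d\bigr\}.
\]
The sets $A_m$ partition $\Sigma$, and they are empty for $m$ below a fixed constant. Therefore
\[
\sum_m|A_m|^{1/2}\,|\cB_t(A_m)|^{1/2}\lesssim(1+\log t)\,t^{(d-\gamma_G)/2+(d+d^3)/(2\ell)},
\]
and it remains to choose $\ell$ large in terms of $\epsilon$.
\end{proof}

\end{document}
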